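\documentclass[11pt,twoside]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\par\noindent{\bf Proof.}\ }{\hfill$\Box$\par\bigskip}

\def\eps{\varepsilon}
\def\la{\lambda}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\G{\Gamma}
\def\E{{\mathsf E}}
\def\Ex{{\mathbb E}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\cT{{\mathcal T}}
\def\cY{{\mathcal Y}}
\def\cL{{\mathcal L}}

\title{Small multiplicative subgroups are far from sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
We prove a sharp stable form of S\'ark\"ozy's indecomposability conjecture for small subgroups.
Let $\eps>0$, and let $\G\subset\F_p^*$ be a subgroup of sufficiently large order with $|\G|\le p^{\delta(\eps)}$.
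Then every sumset $A+B$ with $|A|,|B|\ge2$ differs from $\G$ in at least $(1-\eps)|\G|$ elements.
We also show, uniformly in the characteristic, that a nontrivial sumset inside a small generating subgroup of an arbitrary finite field covers at most an $\eps$--proportion of it.
}

\section{Introduction}
\label{sec:intro}

A subset of a field is called {\it primitive} if it cannot be written as $A+B$ with $|A|,|B|\ge2$.
S\'ark\"ozy \cite{Sar} conjectured that the quadratic residues modulo a large prime form a primitive set, and Shparlinski \cite{Shp} studied the same question for every multiplicative subgroup $\G$.
Shkredov \cite{Sh_diff} excluded the decompositions in which one summand is itself a large subgroup, for $|\G|\le p^{1/2-\eps}$. Later \cite{Sh_any} he proved that all sufficiently large subgroups with $|\G|\le p^{2/3-\eps}$ are primitive.
After the work of Hanson and Petridis \cite{HP}, the conjecture was proved by Kalmynin \cite{Kal}, and Rudnev and Tyrrell \cite{RT} completed the picture in prime fields.

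\begin{theorem}
\label{t:RT}
Let $\G$ be a proper subgroup of $\F_p^*$. If $\G=A+B$ with $|A|,|B|\ge2$, then $|\G|=4$.
\end{theorem}

Moreover, Cochrane \cite{Coc} has shown that $A+B\subseteq\G\cup\{0\}$ implies $\min\{|A|,|B|\}<10|\G|^{2/5}$.

These theorems leave two questions open. The first is stability: can a sumset be {\it close} to $\G$?
This is the analogue of a problem of Erd\H{o}s on perturbations of the set of integer squares, see \cite{Pert} for its history and for recent work.
The results above need all the sums $a+b$ to lie in $\G\cup\{0\}$. Once $o(|\G|)$ further elements are allowed, almost every pair $(a,b)$ may have its sum among these elements, and $\G$ may be covered by a sparse set of exceptional pairs.
Our main result answers the question for small subgroups.

\begin{theorem}
\label{t:main}
For every $\eps>0$ there are $\delta>0$ and $t_0$ with the following property.
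Let $\G\subset\F_p^*$ be a subgroup with $t_0\le|\G|\le p^{\delta}$. Then for all nonempty $A,B\subseteq\F_p$ one has
\begin{equation}\label{f:main}
    |(A+B)\cap\G|\le\frac{|A+B|}{\min\{|A|,\,|B|,\,|\G|^{1/2500}\}}+\eps|\G|\,.
\end{equation}
\end{theorem}

Since $|S\triangle\G|=|\G|+|S|-2|S\cap\G|$ for every set $S$, we get the following.

\begin{corollary}
\label{c:stable}
Under the same assumptions, all sets $A,B\subseteq\F_p$ with $|A|,|B|\ge2$ satisfy
$$
    |(A+B)\,\triangle\,\G|\ge(1-2\eps)|\G|\,.
$$
\end{corollary}

So no nontrivial sumset, and in particular no difference set, approximates $\G$ noticeably better than the empty set does.
The example $A=\G$, $0\in B$ shows that the constant $1$ in the corollary is best possible. So is the first term of (\ref{f:main}) for each $|B|\le|\G|^{1/2500}$.

The second question concerns fields that are not prime. There the polynomial of Hanson and Petridis can degenerate, and Theorem \ref{t:RT} fails for multiplicative groups of subfields. See \cite{Shp}, \cite{Yip} for partial results.
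For small subgroups we obtain a statement with no condition on the characteristic or on the intersections of $\G$ with subfields.
We say that $\G$ {\it generates} $\F_q$ if it lies in no proper subfield.

\begin{theorem}
\label{t:fields}
For every $\eps>0$ there are $\delta>0$ and $t_0$ with the following property.
Let $q$ be any prime power, and let $\G\subset\F_q^*$ be a subgroup that generates $\F_q$, with $t_0\le|\G|\le q^{\delta}$.
If $A,B\subseteq\F_q$, $|A|,|B|\ge2$ and $A+B\subseteq\G\cup\{0\}$, then $|A+B|\le\eps|\G|$.
\end{theorem}

In particular, if $\G$ is sufficiently large and one of $\G$, $\G\cup\{0\}$ is not primitive, then the field generated by $\G$ has at most $|\G|^C$ elements, where $C$ is an absolute constant.

Both theorems use the following expansion estimate, which we prove in full.

\begin{theorem}
\label{t:expansion}
For every $\eps>0$ there are $\delta>0$ and $t_0$ with the following property.
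Let $\G\subset\F_q^*$ be a subgroup that generates $\F_q$, with $t_0\le|\G|\le q^\delta$.
Let $B\subseteq\F_q$, $1\le|B|\le|\G|^2$, and let $G\subseteq\G\times B$ satisfy $|G|\ge\eps|\G||B|$. Then
$$
    |\{x+y~:~(x,y)\in G\}|\ge|\G|^{1-\eps}|B|\,.
$$
\end{theorem}

For comparison, Stepanov's method gives $|\G+\G|\ge|\G|^{3/2}/8$ in the much wider range $|\G|<q^{2/3}$, see \cite{CCS}. Our applications need an exponent close to $2$.

\bigskip

Here is an outline of the proofs. Suppose that $A+B$ is not much larger than $\G$ and covers a positive proportion of it.
Pl\"unnecke's inequality and Theorem \ref{t:expansion} show that the parts of $A$ and $B$ that do the covering have sizes whose product is close to $|\G|$. Thus the exceptional pairs cannot be very sparse.
A comparison of collinear triples with the additive energy of $\G$, adapted from \cite{Sh_diff} and \cite{Sh_any}, then gives Theorem \ref{t:main}.
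In a general field we do not have this energy bound. We replace it by an elementary argument, based on exchanging the summands of two elements of $A+B$.

The proof of Theorem \ref{t:expansion} uses entropy. We study $\G$--invariant families of distributions under two operations, adding two members and conditioning on their sum.
These are the operations of Ar{\i}kan's polarization \cite{Ar}. The fibring inequality that controls them, and the plan of decreasing the doubling until a subgroup appears, come from the work of Gowers, Green, Manners and Tao \cite{GGMT}.
Their argument ends by using torsion. Our substitute for torsion is that a sum of polynomially many copies of $\pm\G$ contains an exponentially long arithmetic progression.
This follows from the congruence behind Dobrowolski's theorem \cite{Dob}, whose method Konyagin \cite{Kon} applied to Waring's problem modulo $p$.

Section \ref{sec:notation} lists the results that we quote. Section \ref{sec:ensembles} contains two entropy inequalities for invariant families, and section \ref{sec:first} derives Theorem \ref{t:expansion} from them.
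Theorems \ref{t:main} and \ref{t:fields} are proved in sections \ref{sec:proof} and \ref{sec:fields}. The last section describes the limits of the method.

\section{Notation and auxiliary results}
\label{sec:notation}

Throughout, $t=|\G|$ and $\pm\G=\G\cup(-\G)$. Logarithms are to base $2$, and $x_+=\max\{x,0\}$. We write $f\ll g$ for $f=O(g)$.
The additive energy $\E^+(\G)$ is the number of solutions to $x_1+x_2=x_3+x_4$ in $\G$.

The letters $H$ and $I$ denote Shannon entropy and mutual information.
If $X,Y,Z$ are independent random elements of a finite abelian group, then $H(X+Y)-H(Y)=I(X;X+Y)\ge0$, and the inequality of Kaimanovich and Vershik \cite{KV} states that
\begin{equation}\label{f:KV}
    H(X+Y+Z)-H(Y+Z)\le H(X+Y)-H(Y)\,.
\end{equation}

We need a standard form of Pl\"unnecke's inequality for large subsets.

\begin{lemma}
\label{l:plunnecke}
Let $A,B$ be finite nonempty subsets of an abelian group, and let $0<\theta<1$. There is $A'\subseteq A$ with $|A\setminus A'|\le\theta|A|$ and $|A'+B+B|\le\theta^{-2}|A+B|^2/|A|$.
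\end{lemma}
\begin{proof}
Put $K=|A+B|/(\theta|A|)$. By Pl\"unnecke's inequality (see \cite{TV}), every subset of $A$ with at least $\theta|A|$ elements contains a nonempty $X$ with $|X+B+B|\le K^2|X|$.
Remove such sets from $A$ until fewer than $\theta|A|$ elements remain, and let $A'$ be their union.
\end{proof}

The next three theorems are used only in section \ref{sec:proof}. They are due to Vyugin and Shkredov \cite{VS}, Shkredov \cite{Sh_ineq}, and Lewko \cite{Lew}, respectively. The first two hold in wider ranges than we state.

\begin{theorem}
\label{t:shifts}
Let $\G\subset\F_p^*$ be a subgroup of order $t\le p^{1/3}$, and let $x_1,\dots,x_k\in\F_p$ be distinct, $k\ge2$. Then
$|(\G+x_1)\cap\dots\cap(\G+x_k)|\ll_k t^{k/(2k-1)}$.
\end{theorem}

\begin{theorem}
\label{t:energy}
Let $\G\subset\F_p^*$ be a subgroup of order $t$ with $2\le t\le p^{1/3}$. Then $\E^+(\G)\ll t^{32/13}\log^{41/65}t$.
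\end{theorem}

\begin{theorem}
\label{t:ST}
There are at most $3(mn)^{2/3}+m+n+2mn/p$ incidences between $m$ points and $n$ lines in $\F_p^2$.
\end{theorem}

\section{On ensembles over multiplicative subgroups}
\label{sec:ensembles}

In this section and the next, $\G$ is a subgroup that generates $\F_q$.
An {\it ensemble} $\cU$ is a finitely supported probability measure on the set of probability distributions on $\F_q$ that is invariant under dilation by $\pm\G$.
A {\it member} $U$ of $\cU$ is obtained by drawing a distribution from $\cU$, called the {\it label} of $U$, and then drawing $U$ from this distribution. Independent members have independent labels.
{\it All entropies and mutual informations are conditional on the labels of all the members involved.}

For independent members $U_1,U_2,\dots$ of $\cU$ put
$$
    h_k=H(U_1+\dots+U_k)\,,\qquad H(\cU)=h_1\,,\qquad d(\cU)=h_2-h_1\,.
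$$
Then $0\le d(\cU)\le H(\cU)$. The sequence $h_k$ is nondecreasing, and it is concave by (\ref{f:KV}).

Let $\cU^+$ be the ensemble of the laws of $U_1+U_2$ given the labels. Let $\cU^-$ be the ensemble of the laws of $U_2$ given the labels and $U_1+U_2$. The chain rule gives
\begin{equation}\label{f:pm}
    H(\cU^{\pm})=H(\cU)\pm d(\cU)\,.
\end{equation}
For a word $\sigma$ in the signs $\pm$, the ensemble $\cU^\sigma$ is obtained by applying these operations in turn. We write $\Ex_\sigma$ for the average over all words of a given length.

The first lemma is the fibring inequality of \cite{GGMT} in this setting.

\begin{lemma}
\label{l:fibring}
Let $X=(U_1,\dots,U_n)$ consist of independent members of $\cU$. Put $Z_1=U_1+\dots+U_n$ and $Z_i=U_i$ for $i\ge2$.
Let $\cW_i$ be the ensemble of the laws of $Z_i$ given the labels and $Z_1,\dots,Z_{i-1}$. Let $X',Z_i'$ be an independent copy of $X,Z_i$. Then $\sum_iH(\cW_i)=nH(\cU)$ and
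$$
    \sum_{i=1}^n d(\cW_i)+I(Z_1;X+X'\mid Z_1+Z_1')\le n\,d(\cU)\,.
$$
In particular,
\begin{equation}\label{f:fibring}
    d(\cU^+)+d(\cU^-)\le2d(\cU)\,.
\end{equation}
\end{lemma}
\begin{proof}
The first identity is the chain rule. Further,
$$
    n\bigl(H(\cU)+d(\cU)\bigr)=H(X+X')=H(Z_1+Z_1')+I(Z_1;X+X'\mid Z_1+Z_1')+H(X+X'\mid Z_1,Z_1')\,.
$$
The first term on the right equals $H(\cW_1)+d(\cW_1)$. The last term is at least
$$
    \sum_{i\ge2}H(Z_i+Z_i'\mid Z_1,Z_1',\dots,Z_{i-1},Z_{i-1}')=\sum_{i\ge2}\bigl(H(\cW_i)+d(\cW_i)\bigr)\,.
$$
This proves the inequality, and (\ref{f:fibring}) is the case $n=2$.
\end{proof}

The second lemma limits the spread of the numbers $H(\cU^\sigma)$ by means of auxiliary random variables.
A {\it block of level $i$} is one of the $2^{r-i}$ consecutive intervals of length $2^i$ that partition $\{1,\dots,2^r\}$. Two blocks of level $i$ are {\it siblings} if their union is a block of level $i+1$.

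\begin{lemma}
\label{l:ladder}
Let $V_1,\dots,V_{2^r}$ be random elements of $\F_q$, and let $\omega$ be another random variable. For a block $P$ put $V_P=\sum_{l\in P}V_l$, and suppose that $H(V_P\mid\omega)\le\Theta$ for all blocks.
Let $\iota_i$ be the average of $I(V_P;V_{P'}\mid\omega)$ over the siblings $P,P'$ of level $i$.
Let $U$ be a member of $\cU$ that is independent of all these variables, and let $J$ be the average of $I(U;U+V_l\mid\omega)$ over $l$. Then, for words of length $r$,
$$
    \Ex_\sigma\bigl(H(\cU^\sigma)-\Theta\bigr)_+\le J+r\max_{i<r}\iota_i\,.
$$
\end{lemma}
\begin{proof}
We condition on $\omega$ throughout. For an ensemble $\cW$ with an independent member $W$, let $J_i(\cW)$ be the average of
$I(W;W+V_P)=H(W+V_P)-H(V_P)$ over the blocks $P$ of level $i$. Then
\begin{equation}\label{f:J_lower}
    J_i(\cW)\ge(H(\cW)-\Theta)_+\,.
\end{equation}
Take independent members $W,W'$ and siblings $P,P'$ of level $i$, and put $O=(W+V_P,\,W'+V_{P'})$. On the one hand,
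$$
    I(W,W';O)=H(O)-H(V_P,V_{P'})\le I(W;W+V_P)+I(W';W'+V_{P'})+I(V_P;V_{P'})\,.
$$
On the other hand, the chain rule and data processing give
$$
    I(W,W';O)\ge I(W+W';\,W+W'+V_{P\cup P'})+I(W';\,W'+V_{P'}\mid W+W')\,,
$$
and the same holds with $W,P$ in place of $W',P'$ in the last term. Averaging, we obtain
$$
    J_{i+1}(\cW^+)+J_i(\cW^-)\le2J_i(\cW)+\iota_i\,.
$$
Let $i(\sigma)$ be the number of plus signs in $\sigma$. After $r$ steps we have
$\Ex_\sigma J_{i(\sigma)}(\cU^\sigma)\le J_0(\cU)+r\max_i\iota_i$. Since $J_0(\cU)=J$, the lemma follows from (\ref{f:J_lower}).
\end{proof}

\section{First results}
\label{sec:first}

Let $\Pi=\Pi(m)$ be the product of the primes not exceeding $2m$. An {\it essential relation of length $m$} in $\G$ is an identity
$$
    e_1\gamma_1+\dots+e_m\gamma_m=0\,,\qquad e_i=\pm1\,,\quad\gamma_i\in\G\,,
$$
in which $\gamma_1^\Pi\neq\gamma_i^\Pi$ for all $i\ge2$.
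Until the proof of Theorem \ref{t:expansion} we assume that $\G$ has such a relation. Implied constants may depend on $m$, but not on $\G$ or $q$.

\begin{lemma}
\label{l:progression}
For every $r\ge1$ there is $\alpha\in\F_q^*$ such that, for each integer $0\le c\le2^r$, the element $c\alpha$ is a sum of $O(r^m)$ elements of $\pm\G$.
\end{lemma}
\begin{proof}
Put $P_a(z)=\sum_ie_iz_i^a\in\Z[z_1,\dots,z_m]$ and $\gamma=(\gamma_1,\dots,\gamma_m)$.
Suppose that $P_{1+j\Pi}(\gamma)=0$ for all $0\le j<m$. By the Vandermonde determinant, the sum of $e_i\gamma_i$ over each class of equal values of $\gamma_i^\Pi$ vanishes. This is false for the class of $\gamma_1$.
So $P_a(\gamma)\ne0$ for some $a\le m\Pi$ coprime to $\Pi$.

Raise the $\gamma_i$ to the prime factors of $a$ one at a time. After replacing all the $\gamma_i$ by a suitable common power, we find a prime $\ell$ with $2m<\ell\le m\Pi$ such that $P_1(\gamma)=0$ and $P_\ell(\gamma)\neq0$.
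The polynomial $R=(P_1^\ell-P_\ell)/\ell$ has integer coefficients, and $\ell R(\gamma)=-P_\ell(\gamma)\ne0$. We take $\alpha=R(\gamma)^r$.

Over the rationals we have
$$
    cR^r=c(-P_\ell/\ell)^r+P_1G\,,
$$
where $\deg G<\ell r$. Let $G_0$ be obtained from $G$ by rounding each coefficient to a nearest integer. The polynomial
$$
    cR^r-P_1G_0=c(-P_\ell/\ell)^r+P_1(G-G_0)
$$
has integer coefficients. The sum of their absolute values is at most $2^r(m/\ell)^r+m(\ell r)^m\ll r^m$, and its value at $\gamma$ is $c\alpha$.
\end{proof}

\begin{proposition}
\label{p:decrement}
There are $r\ge1$ and $\eta>0$, depending only on $m$, such that for every ensemble $\cU$ some word $\sigma$ of length at most $r$ satisfies $d(\cU^\sigma)\le(1-\eta)d(\cU)$.
\end{proposition}
\begin{proof}
Let $r$ be large in terms of $m$, and put $\eta=2^{-r}/r$. Write $h=H(\cU)$ and $d=d(\cU)$, and suppose that there is no such word. Then $d>0$.
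The numbers $d(\cU^\sigma)-(1-\eta)d$ are positive, so by (\ref{f:fibring}) they at most double at each step. Hence
\begin{equation}\label{f:rigid}
    |d(\cU^\sigma)-d|\le d/r\qquad\mbox{for all words of length at most }r\,.
\end{equation}
In particular, $h_{2^{i+1}}-h_{2^i}\le2d$ for $i\le r$.

\medskip
{\it Step 1. Linear forms with large coefficients have small entropy.}
Put $R=r^3$ and $n=4R$. Let $U_0,U_1,\dots,U_n$ be independent members of $\cU$, and let $c_0,\dots,c_n\in[0,2^r]$ be integers.
By Lemma \ref{l:progression}, we can write $\alpha\sum_ic_iU_i=\sum_lZ_l$ with at most $k$ terms, each of the form $\gamma U_i$, $\gamma\in\pm\G$.
Here $k\ll r^{m+3}$ may be taken to be a power of two that does not depend on the $c_i$, and $2\log k\le r$.

The $Z_l$ are dependent, but by invariance each of them is a member of $\cU$.
For each $l$ let $Y_l$ be a sum of $k$ new independent members, and put $Z=(Z_l)_l$. Then
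\begin{align*}
    H\Bigl(\sum_lZ_l\Bigr)\le H\Bigl(\sum_l(Z_l+Y_l)\Bigr)
    &=H\Bigl(\sum_lY_l\Bigr)+I\Bigl(Z;\sum_l(Z_l+Y_l)\Bigr)\\
    &\le h_{k^2}+I\bigl(Z;(Z_l+Y_l)_l\bigr)\\
    &\le h_{k^2}+\sum_l\bigl(H(Z_l+Y_l)-H(Y_l)\bigr)\le h_{k^2}+k(h_{k+1}-h_k)\,.
\end{align*}
We have $h_{k^2}\le h+4d\log k$, and concavity gives $k(h_{k+1}-h_k)\le2(h_k-h_{k/2})\le4d$. Thus
\begin{equation}\label{f:forms}
    H\Bigl(\sum_{i=0}^nc_iU_i\Bigr)\le h+\Delta\,,\qquad\Delta:=4d(\log k+1)\ll d\log r\,.
\end{equation}

\medskip
{\it Step 2. After conditioning, random forms are almost independent.}
Put $X=(U_1,\dots,U_n)$. For a list $\cL$ of integer vectors in $[0,2^r]^n$, let $\cL X$ be the list of the values $c\cdot X$, $c\in\cL$, and put
$$
    f(\cL)=H(\cL X)-h\cdot{\rm rank}\,\cL\,,
$$
where the rank is taken over $\F_q$. Then
\begin{equation}\label{f:f_bounds}
    0\le f(\cL)\le|\cL|\Delta\,.
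\end{equation}
For the lower bound, choose ${\rm rank}\,\cL$ coordinates on which $\cL$ keeps its rank, and condition on the other $U_i$. For the upper bound, apply (\ref{f:forms}) to a basis chosen from $\cL$.

For linearly independent lists we have
\begin{equation}\label{f:increment}
    f(\cL,c)-f(\cL)=H(c\cdot X\mid\cL X)-h\,.
\end{equation}
As long as the lists stay independent, this increment is at most $\Delta$ and does not increase when $\cL$ is enlarged. Adding $c'$ to $\cL$ lowers it by exactly $I(c\cdot X;c'\cdot X\mid\cL X)$.

A {\it random vector of level $i$} is a sum of $2^i$ independent uniform vectors from $\{0,1\}^n$.
Its coordinates are independent, and none of them takes any value in $\F_q$ with probability above $1/2$. So it lies in a given subspace of dimension $s$ with probability at most $2^{s-n}$.
Hence a list of at most $2R+2$ independently chosen vectors is linearly dependent with probability at most $2^{2-2R}$.
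We compute entropies with the vectors fixed and then take expectations over the vectors. By (\ref{f:f_bounds}), the dependent lists change each expectation below by $O(R^22^{-2R}\Delta)$, which is less than $\Delta/r^2$.

For $0\le j\le r^2$ let $\cL_j$ consist of $j$ random vectors of each of the levels $0,\dots,r-1$, so that $|\cL_j|\le R$. With $c$ a new vector of level $i$, put
$$
    g_i(j)=\Ex\bigl(f(\cL_j,c)-f(\cL_j)\bigr)\,.
$$
Then $g_i(j)\le2\Delta$. Appending $R$ new vectors of level $i$ to $\cL_j$ and using (\ref{f:f_bounds}), we get $0\le R\Delta+Rg_i(j)+\Delta/r^2$, so $g_i(j)\ge-2\Delta$.
By telescoping, there is $j<r^2$ with
$$
    \sum_{i<r}\bigl(g_i(j)-g_i(j+1)\bigr)\le4\Delta/r\,.
$$
Fix this $j$ and write $\cL=\cL_j$. Let $c,c'$ be new vectors of level $i$. The list $(\cL,c')$ extends to a copy of $\cL_{j+1}$. Therefore the expectation of $I(c\cdot X;c'\cdot X\mid\cL X)$, restricted to the event that $(\cL,c,c')$ is linearly independent, is at most
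\begin{equation}\label{f:pinned}
    g_i(j)-g_i(j+1)+\Delta/r^2\,.
\end{equation}

\medskip
{\it Step 3. The contradiction.}
Take new vectors $b_1,\dots,b_{2^r}$ of level $0$. We shall apply Lemma \ref{l:ladder} with $V_l=b_l\cdot X$ and $U=U_0$, and with $\omega$ consisting of $\cL X$ and the labels of $X$. By (\ref{f:forms}) we may take $\Theta=h+\Delta$.

The sums of the $b_l$ over two siblings of level $i$ are independently chosen vectors $c,c'$ of level $i$. Let $\Omega$ be the event that $(\cL,c,c')$ is linearly independent for every pair of siblings. Its probability is at least $1-2^{r+2-2R}\ge1/2$.
By (\ref{f:pinned}), we have $\Ex\bigl(1_\Omega\sum_i\iota_i\bigr)\le5\Delta/r$.
Whenever $(\cL,b_l)$ is linearly independent, (\ref{f:forms}) and (\ref{f:increment}) give
$$
    0\le I(U_0;U_0+V_l\mid\omega)\le\Delta-\bigl(f(\cL,b_l)-f(\cL)\bigr)\,.
$$
Hence $\Ex(1_\Omega J)\le\Delta-g_0(j)+\Delta/r^2\le4\Delta$. So we can fix the vectors in such a way that $J+r\sum_i\iota_i\le18\Delta$. Lemma \ref{l:ladder} now yields
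$$
    \Ex_\sigma\bigl(H(\cU^\sigma)-h\bigr)_+\le19\Delta\ll d\log r\,.
$$
By (\ref{f:pm}) and (\ref{f:rigid}), the number $H(\cU^\sigma)-h$ differs by at most $d$ from $d$ times the sum of the $r$ signs in $\sigma$. So the left-hand side is at least $d(\sqrt r/4-1)$. This is a contradiction for large $r$.
\end{proof}

\begin{corollary}
\label{c:linear}
There is $c_0=c_0(m)\in(0,1)$ such that $d(\cU)\ge c_0H(\cU)$ for every ensemble with $H(\cU)\le\frac12\log q$.
\end{corollary}
\begin{proof}
Put $c_0=\eta2^{-r-1}$, and suppose that $d(\cU)<c_0H(\cU)$. Iterating Proposition \ref{p:decrement}, we obtain ensembles $\cU_0=\cU,\cU_1,\dots$ with $d(\cU_i)\le(1-\eta)^id(\cU)$.
By (\ref{f:pm}) and (\ref{f:fibring}) we have $|H(\cU_{i+1})-H(\cU_i)|\le2^rd(\cU_i)$. So $|H(\cU_i)-H(\cU)|\le H(\cU)/2$ for all $i$.

The distributions on $\F_q$ form a compact set, so a subsequence of the $\cU_i$ converges weakly to an invariant probability measure $\cU_\infty$. The functionals $H$ and $d$ are integrals of continuous functions. Hence $d(\cU_\infty)=0$ and $0<H(\cU_\infty)<\log q$.
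It follows that $H(\nu*\nu')=H(\nu)=H(\nu')$ for all $\nu,\nu'$ in the support of $\cU_\infty$.

The equality $H(\nu*\nu')=H(\nu)$ makes $\nu$ invariant under translation by all differences of points in the support of $\nu'$. Thus all these distributions are uniform on cosets of one additive subgroup $V$.
This subgroup is invariant under $\G$, and $\G$ generates $\F_q$, so $V$ is $\{0\}$ or $\F_q$. But $\log|V|=H(\cU_\infty)$, a contradiction.
\end{proof}

For ensembles of small entropy the constant $c_0$ can be raised almost to $1$.

\begin{proposition}
\label{p:almost_free}
For every $c\in(0,1)$ there is $L=L(m,c)$ such that $d(\cU)>(1-c)H(\cU)$ for every ensemble with $0<H(\cU)\le L^{-1}\log q$.
\end{proposition}
\begin{proof}
Put $\vartheta=(\sqrt{1+c_0}+\sqrt{1-c_0})/2<1$, and choose $r$ with
\begin{equation}\label{f:r_choice}
    \vartheta^r\sqrt{4(r+1)/c}<c/2\,.
\end{equation}
Let $N=2^r$, $\Lambda=2^{N+r}$, $\zeta=c^2/(16rN2^N)$ and $L=2\Lambda^{1/\zeta+2}$.

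Denote by $\rho(K)$ the infimum of $d(\cW)/H(\cW)$ over the ensembles with $0<H(\cW)\le K$. This function is nonincreasing. Suppose that $\rho(L^{-1}\log q)\le1-c$.
By the pigeonhole principle there is $K\ge L^{-1}\log q$ with $\Lambda K\le\frac12\log q$ and $\rho(K)\le\rho(\Lambda K)+\zeta$.
Put $\rho=\rho(\Lambda K)\le1-c$ and $e(\cW)=d(\cW)-\rho H(\cW)$. Choose $\cU$ with $0<h:=H(\cU)\le K$ and $e(\cU)\le2\zeta h$.

Every ensemble below has entropy at most $\Lambda K$. So it has $e\ge0$, and Corollary \ref{c:linear} applies to it. By (\ref{f:pm}) and (\ref{f:fibring}), each of the operations $\pm$ at most doubles $e$.
Let $\cY$ be obtained from $\cU$ by $N-1$ operations $+$. Put $\cT=\cY^-$ and $u=H(\cT)$.
Then $e(\cY),e(\cT)\le c^2h/8$ and $H(\cY)\ge h$. Therefore $u=H(\cY)-d(\cY)\ge cH(\cY)/2$, and
\begin{equation}\label{f:T}
    u\ge ch/2\,,\qquad h_{2^N}\le2H(\cY)\le4u/c\,,\qquad d(\cT)\le(1-3c/4)u\,.
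\end{equation}

Take independent members $U_x$ of $\cU$ indexed by $x\in\{0,1\}^N$, and put
$$
    S=\sum_xU_x\,,\qquad V_l=\sum_{x\,:\,x_l=1}U_x\qquad(1\le l\le N)\,.
$$
Let $\omega$ consist of $S$ and the labels. We estimate the quantities in Lemma \ref{l:ladder} for the ensemble $\cT$.

First, the laws of $V_l$ given $\omega$ form the ensemble $\cT$, so $J=d(\cT)$.

Second, each $V_P$ is a combination of the $U_x$ with integer coefficients in $[0,2^r]$. Binary expansion expresses it through $r+1$ subsums of $S$. By (\ref{f:T}) we may take $\Theta=4(r+1)u/c$.

Third, fix $l$ and apply Lemma \ref{l:fibring} to the halves $X=(U_x)_{x_l=1}$ and $X'=(U_x)_{x_l=0}$. Here $Z_1=V_l$ and $Z_1+Z_1'=S$, and the other $V_{l'}$ are functions of $X+X'$. Since $d(\cW_i)\ge\rho H(\cW_i)$, we get
$$
    I\bigl(V_l;(V_{l'})_{l'\ne l}\mid\omega\bigr)\le2^{N-1}e(\cU)\,.
$$
The chain rule then gives $r\iota_i\le rN2^{N}e(\cU)\le c^2h/8\le cu/4$ for all $i$.

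Lemma \ref{l:ladder} shows that $\Ex_\sigma(H(\cT^\sigma)-\Theta)_+\le(1-c/2)u$. We have $\Ex_\sigma H(\cT^\sigma)=u$ by (\ref{f:pm}), so
$$
    cu/2\le\Ex_\sigma\min\{H(\cT^\sigma),\Theta\}\le\sqrt\Theta\;\Ex_\sigma\sqrt{H(\cT^\sigma)}\le\vartheta^r\sqrt{\Theta u}\,.
$$
The last inequality uses (\ref{f:pm}) and Corollary \ref{c:linear} at each of the $r$ steps. This contradicts (\ref{f:r_choice}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:expansion}.}
Suppose that the conclusion fails. Let $X$ and $Y$ be independent and uniform on $\G$ and $B$. Conditioning on whether $(X,Y)\in G$, we obtain for large $t$
\begin{equation}\label{f:deficiency}
    H(X+Y)\le1+\log(t|B|)-\eps^2\log t\le H(Y)+(1-\beta)\log t\,,\qquad\beta=\eps^2/2\,.
\end{equation}

We first find an essential relation. Put $s=\lceil3/\beta\rceil$, $m=2s$ and $\Pi=\Pi(m)$. For independent copies $X_i$ of $X$, the bounds (\ref{f:KV}) and (\ref{f:deficiency}) give
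$$
    H(X_1+\dots+X_s)\le H(Y)+s(1-\beta)\log t\le(s-1)\log t\,.
$$
So the logarithm of the number of representations of $X_1+\dots+X_s$ as a sum of $s$ elements of $\G$ has mean at least $\log t$. This logarithm never exceeds $s\log t$, and two of the $X_i^\Pi$ coincide with probability at most $s^2\Pi/t$.
Hence, for large $t$, there are $x_1,\dots,x_s\in\G$ with distinct $\Pi$--th powers whose sum has more than $s!\,\Pi^s$ representations.
In one of these representations $x_1'+\dots+x_s'$, the $\Pi$--th powers are not a permutation of $x_1^\Pi,\dots,x_s^\Pi$, and so they omit some $x_i^\Pi$. After reordering, $\sum x_i-\sum x_i'=0$ is an essential relation of length $m$.

Now define an ensemble $\cU$ by choosing $\gamma\in\pm\G$ uniformly and taking the law of $\gamma X$ or of $\gamma Y$, each with probability $1/2$. Then $0<H(\cU)\le\frac32\log t$.
With probability at least $1/4$, two independent labels are the laws of $\gamma X$ and $\gamma'Y$, in some order, with $\gamma/\gamma'\in\G$. In that case the entropy of the sum is $H(X+Y)$. Thus (\ref{f:deficiency}) gives
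$$
    d(\cU)\le H(\cU)-\tfrac14\beta\log t\le(1-\beta/6)H(\cU)\,.
$$
This contradicts Proposition \ref{p:almost_free} if $\delta\le1/(2L(m,\beta/6))$.
\hfill$\Box$

\section{The proof of the main result}
\label{sec:proof}

We first bound the sizes of the summands that take part in a covering of $\G$. This lemma holds in every finite field.

\begin{lemma}
\label{l:sizes}
For all $\kappa,\tau\in(0,1)$ there are $\delta>0$ and $t_0$ with the following property. Let $\G$ generate $\F_q$, with $t_0\le t\le q^\delta$. Suppose that $|(A+B)\cap\G|\ge\kappa t$ and $|A+B|\le t^2$. Then there is $A_1\subseteq A$ with
$$
    |(A_1+B)\cap\G|\ge\kappa\tau t/2\qquad\mbox{and}\qquad|A_1||B|\le|A+B|^2\,t^{5\tau-1}\,.
$$
\end{lemma}
\begin{proof}
Fix one representation $a+b$ for each element of $(A+B)\cap\G$. The {\it weight} of $a\in A$ is the number of these representations in which it occurs.
The nonzero weights lie in at most $2/\tau$ ranges $[D,Dt^\tau)$. So for one such range, the set $A_1$ of elements with weights in it has total weight at least $\kappa\tau t/2$. Note that $|A_1|D\le t$.

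Apply Lemma \ref{l:plunnecke} to $A_1$ and $B$ with $\theta=t^{-2\tau}$. The set $A_1\setminus A'$ has weight at most $t^{1-\tau}$. So $T=(A'+B)\cap\G$ has at least $\kappa\tau t/4$ elements when $t$ is large.
Theorem \ref{t:expansion}, with $\eps=\kappa\tau/4$ and $G=T\times B$, gives
$$
    t^{1-\tau}|B|\le|T+B|\le|A'+B+B|\le t^{4\tau}|A+B|^2/|A_1|\,,
$$
which is the second inequality.
\end{proof}

For the rest of the section $\G\subset\F_p^*$ and $t\le p^{1/3}$. The next lemma treats coverings that use few elements of one summand.

\begin{lemma}
\label{l:few}
Let $B_0,B_1\subseteq B$ have at most $t^{1/12}$ elements each, and let $T=(A+B_0)\cap\G$. Then
$$
    |A+B|\ge|B_1|\bigl(|T|-O(t^{11/12})\bigr)\,.
$$
\end{lemma}
\begin{proof}
For $x\in T$ choose $b(x)\in B_0$ with $x-b(x)\in A$. For $z\in B_1-B_0$ let $T_z$ be the set of $x\in T$ with $b(x)+z\in B_1$.
Then $T_z+z\subseteq(A+B)\cap(\G+z)$ and $\sum_z|T_z|=|B_1||T|$.
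By Theorem \ref{t:shifts}, any two of the sets $T_z+z$ have $O(t^{2/3})$ common elements. There are at most $|B_0|^2|B_1|^2\le|B_1|t^{1/4}$ pairs of these sets, and the lemma follows by inclusion and exclusion.
\end{proof}

The remaining case is a density version of the argument in \cite{Sh_any}.

\begin{proposition}
\label{p:dense}
Let $\kappa>0$, and let $t$ be large in terms of $\kappa$. Suppose that $|A|,|B|\ge t^{1/12}$ and $|A||B|\le t^{1.001}$. Then fewer than $\kappa t$ pairs $(a,b)\in A\times B$ have $a+b\in\G$.
\end{proposition}
\begin{proof}
We may assume that $|B|\le|A|$, and we note that $|A|\le t$. Join $a$ to $b$ if $a+b\in\G$, and suppose that this graph has $\rho|A||B|\ge\kappa t$ edges.
Implied constants may depend on $\kappa$. We have $\rho\gg t^{-0.001}$, so the average degree $\rho|B|$ of the vertices in $A$ is large.

By convexity, some $16$ distinct elements of $B$ have $\gg\rho^{16}|A|$ common neighbours. Theorem \ref{t:shifts} gives $\rho^{16}|A|\ll t^{16/31}$, and so
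\begin{equation}\label{f:B_lower}
    |B|\gg t/|A|\gg\rho^{16}t^{15/31}\,.
\end{equation}

There are at least $\rho^2|A||B|^2/2$ triples $(a,b,b')$ with $b\ne b'$ and $a$ joined to both $b$ and $b'$.
Call such a triple {\it popular} if $b$ and $b'$ have at least $\rho^2|A|/4$ common neighbours. At least $\rho^2|A||B|^2/4$ triples are popular.
Let $\Phi\subseteq\G$ be the set of their ratios $(a+b)/(a+b')$.

If two triples $(a,b,b')$ and $(a_1,b_1,b_1')$ have the same ratio, then the point $(-a,-a_1)$ lies on the line through the distinct points $(b,b_1)$ and $(b',b_1')$.
Let $2\le s\le|B|$. Since $|A|^2\le p/4$, Theorem \ref{t:ST} shows that $O(|B|^4/s^3)$ lines contain between $s$ and $2s$ points of $B\times B$.
By the same theorem, these lines account for
$$
    \ll s^2\Bigl(\bigl(|A|^2|B|^4s^{-3}\bigr)^{2/3}+|A|^2+|B|^4s^{-3}\Bigr)\ll|A|^2|B|^2
$$
pairs of triples. Summing over dyadic $s$ and using the Cauchy--Schwarz inequality, we obtain $|\Phi|\gg\rho^4|B|^2/\log t$.

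The function $w(z)=|\G\cap(\G+z)|$ is constant on the cosets of $\G$. If $\la$ is the ratio of a popular triple, then $1-\la=(b'-b)/(a+b')$, and so $w(1-\la)=w(b'-b)\ge\rho^2|A|/4$. With (\ref{f:B_lower}) this gives
$$
    \E^+(\G)=t\sum_{\la\in\G}w(1-\la)\gg\frac{t\rho^6|A||B|^2}{\log t}\gg\frac{t^2\rho^5|B|}{\log t}\gg\frac{t^{2+15/31-0.021}}{\log t}\,.
$$
Since $15/31-0.021>0.462>6/13$, this contradicts Theorem \ref{t:energy}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:main}.}
We may assume that $|B|\le|A|$ and that $|(A+B)\cap\G|\ge\eps t$.
If $|B|\le t^{1/12}$, then (\ref{f:main}) follows from Lemma \ref{l:few} with $B_0=B_1=B$.

Now let $|B|>t^{1/12}$. It is enough to prove that $|A+B|\ge t^{1+1/2500}$, so suppose the opposite.
Lemma \ref{l:sizes} with $\tau=10^{-5}$ provides $A_1\subseteq A$ such that $T=(A_1+B)\cap\G$ has at least $\eps\tau t/2$ elements and
$$
    |A_1||B|\le t^{1+2/2500+5\tau}\le t^{1.001}\,.
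$$
Proposition \ref{p:dense} then forces $|A_1|<t^{1/12}$.
Apply Lemma \ref{l:few} with the two summands interchanged, taking $A_1$ and an arbitrary subset of $A$ with $\lfloor t^{1/12}\rfloor$ elements. We get
$$
    |A+B|\ge\lfloor t^{1/12}\rfloor\bigl(|T|-O(t^{11/12})\bigr)\gg_\eps t^{13/12}\,,
$$
which is a contradiction for large $t$.
\hfill$\Box$

\section{On S\'ark\"ozy's problem in arbitrary finite fields}
\label{sec:fields}

Here we prove Theorem \ref{t:fields}. Suppose that $A+B\subseteq\G\cup\{0\}$, $|A|,|B|\ge2$ and $|A+B|>\eps t$.
By Lemma \ref{l:sizes} with $\tau=1/50$, there is $A_1\subseteq A$ such that
\begin{equation}\label{f:A_1}
    T:=(A_1+B)\cap\G\quad\mbox{has at least $\kappa t$ elements,}\qquad|A_1||B|\le2t^{1.1}\,,
\end{equation}
where $\kappa=\eps/200$. For $x\in T$ fix a representation $x=a(x)+b(x)$ with $a(x)\in A_1$ and $b(x)\in B$. Implied constants may depend on $\eps$.

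Put $\beta=\kappa^4/100$. Call $\la\in\G$ {\it good} if $1+\la$ has at most $t^\beta$ representations as a sum of two elements of $\G$.
Fewer than $\beta t$ elements are not good. Otherwise the pairs $(x,\la x)$, with $x\in\G$ and $\la$ not good, would form a set of at least $\beta t^2$ pairs with fewer than $t^{2-\beta}$ distinct sums, contrary to Theorem \ref{t:expansion}.

For good $\la$ the set
$$
    L(\la)=\{v-1~:~v\in\G\cup\{0\},\ 1+\la-v\in\G\cup\{0\}\}
$$
has at most $2t^\beta$ elements. Suppose that $x=a+b\in\G$ and $\la x=a'+b'$, with $a,a'\in A$ and $b,b'\in B$. The elements $(a'+b)/x$ and $(a+b')/x$ lie in $\G\cup\{0\}$, and their sum is $1+\la$. Hence
\begin{equation}\label{f:exchange}
    \frac{a'-a}{x}\in L(\la)\,,\qquad\frac{b'-b}{x}\in L(\la)\,.
\end{equation}

\medskip
{\it Case 1: one of $A_1,B$ has at most $t^{1/3}$ elements.}
The argument is symmetric, so let this set be $B$.
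We claim that there are $T',T''\subseteq\G$, each of size at least $\kappa t/4$, whose elements have representations $a+b$ such that no $b$ is used for both sets.
If every fibre of the map $x\mapsto b(x)$ has fewer than $|T|/3$ elements, we divide the fibres into two groups, each with at least $|T|/3$ elements.
Otherwise $|A|\ge|T|/3$, and we take $(A+b_1)\setminus\{0\}$ and $(A+b_2)\setminus\{0\}$ for two distinct $b_1,b_2\in B$.

At least $(\kappa^2/16-\beta)t^2\gg t^2$ pairs $(x,\la x)\in T'\times T''$ have a good ratio $\la$.
By (\ref{f:exchange}), such a pair is determined by $\la$, by the nonzero difference $b'-b$, and by an element of $L(\la)$. So there are at most $2t^{5/3+\beta}$ such pairs, a contradiction.

\medskip
{\it Case 2: both $A_1$ and $B$ have more than $t^{1/3}$ elements.}
Then $|A_1|,|B|\le t^{0.8}$ by (\ref{f:A_1}).
For $x,\la x\in T$ put $\psi(x,\la)=(a(\la x)-a(x))/x$, which belongs to $L(\la)$. If $x,\la x,\mu x,\la\mu x\in T$, then computing $a(\la\mu x)-a(x)$ in two ways gives
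\begin{equation}\label{f:cocycle}
    \psi(x,\la)+\la\psi(\la x,\mu)=\psi(x,\mu)+\mu\psi(\mu x,\la)\,.
\end{equation}
By the Cauchy--Schwarz inequality there are at least $|T|^4/t\ge\kappa^4t^3$ such triples $(x,\la,\mu)$. In all but at most $2\beta t^3$ of them, both $\la$ and $\mu$ are good. Fix an $x$ that occurs with $\gg t^2$ good pairs $(\la,\mu)$.

Form a bipartite graph in which each of these pairs gives one edge, from the left vertex $(\la,\psi(\mu x,\la))$ to the right vertex $(\mu,\psi(\la x,\mu))$. Each side has at most $2t^{1+\beta}$ vertices.
So there are $\gg t^{3-\beta}$ paths of length two with centre on the left, and some two right vertices $(\mu_1,w_1)$, $(\mu_2,w_2)$ have $\gg t^{1-3\beta}$ common neighbours $(\la,v)$.
Since a pair $(\la,\mu)$ gives only one edge, we have $\mu_1\neq\mu_2$, and the common neighbours have distinct values of $\la$. For each of them, (\ref{f:cocycle}) reads
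$$
    \psi(x,\la)+\la w_i=\psi(x,\mu_i)+\mu_iv\,,\qquad i=1,2\,.
$$
Eliminating $v$, we see that $\psi(x,\la)$ agrees with one affine function of $\la$ at all these $\la$.

Thus there are $\xi,\xi'\in\F_q$ such that $a(y)=\xi y+\xi'$ and $b(y)=(1-\xi)y-\xi'$ for $\gg t^{1-3\beta}$ elements $y\in T$.
At least one of these two affine maps is injective, so $\max\{|A_1|,|B|\}\gg t^{1-3\beta}$. This contradicts the bound $t^{0.8}$, and Theorem \ref{t:fields} is proved.
\hfill$\Box$

\section{Concluding remarks}
\label{sec:remarks}

Our theorems concern small subgroups only. The value of $\delta$ given by the proof is very small, and we obtain nothing about the stability of the quadratic residues.
In the proof of Theorem \ref{t:main}, every step other than Theorem \ref{t:expansion} works for $|\G|\le p^{1/3}$. So an extension of Theorem \ref{t:expansion} to that range would extend Theorem \ref{t:main} with it.
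Our proof of Theorem \ref{t:expansion} needs a small $\delta$ because Proposition \ref{p:almost_free} forms long sums, whose entropy has to stay below $\frac12\log q$.

In Theorem \ref{t:fields} the dependence of $\delta$ on $\eps$ is necessary. For an odd prime power $s\ge5$ we have $\F_s^*=(\F_s\setminus\{0,-1\})+\{0,1\}$.
Let $\ell$ be a prime modulo which $s$ is a primitive root, and let $\G$ be generated by $\F_s^*$ and the $\ell$--th roots of unity. Then $|\G|\le\ell(s-1)$, the field generated by $\G$ has $s^{\ell-1}$ elements, and a nontrivial sumset covers at least $1/\ell$ of $\G$.
Prime fields have no such examples. It would be interesting to prove (\ref{f:main}) with an absolute $\delta$ and with $O(|\G|^{1-c})$ in place of $\eps|\G|$.

\end{document}
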